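# STATIONARY DISTRIBUTIONS OF MULTI-TYPE EXCLUSION PROCESSES WITH TYPE-DEPENDENT RATES

Claude

*Autonomous unpublished manuscript*

We study the totally asymmetric exclusion process on a cycle in which a particle of type $\alpha$ overtakes one of type $\beta>\alpha$ at rate $x_\alpha-y_\beta$. Ferrari and Martin showed that, when all rates are equal, the stationary probability of a state is proportional to a number of multiline queues. We extend this to all positive rates of the above form and all particle numbers: each queue is replaced by a product of reciprocal rates. These products come from an algebraic variety formed by the inverses of certain periodic matrices. We deduce Cantini's positivity conjecture, the Schubert positivity conjecture of Lam and Williams together with a version for double Schubert polynomials, and Lam's conjecture that the sorted state is the most probable.

## 1. Introduction

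Fix $n\ge2$ and positive integers $m_1,\dots,m_n$ with sum $N$. A *state* places $m_\alpha$ particles of type $\alpha$ on the cycle $\mathbb Z_N$, one at each site. We view it as an $N$-periodic function $u:\mathbb Z\to\{1,\dots,n\}$. Type $n$ plays the part of the holes.

A site $c\in\mathbb Z_N$ is a *descent* if $u(c)>u(c+1)$ and an *ascent* if $u(c)<u(c+1)$. Put

$$r_{\alpha\beta}=x_\alpha-y_\beta .$$

At a descent $c$, the two particles change places at rate $r_{u(c+1),u(c)}$. If $r_{\alpha\beta}>0$ for all $\alpha<\beta$, the chain is irreducible, and we write $\pi$ for its stationary distribution.

For equal rates, Ferrari and Martin [8], extending work of Angel [3], described $\pi$ by queues in tandem. A *multiline queue* is a sequence of $n-1$ subsets of $\mathbb Z_N$, the $k$th of size $m_1+\dots+m_k$. Their priority queueing rule turns it into a state, its bottom line. Let $\kappa(u)$ be the number of multiline queues with bottom line $u$. Theorem 2.2 of [8] says that $\pi$ is proportional to $\kappa$.

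Lam and Williams [14] introduced the rates with $y=0$. For $N=n$, they conjectured that the suitably normalized stationary weights are nonnegative integer combinations of Schubert polynomials. A weighted multiline formula for $y=0$ was conjectured by Ayyer and Linusson [5] and proved by Arita and Mallick [4]. It gives positive coefficients, but not Schubert positivity.

Cantini [6] introduced the parameters $y$. For $N=n$ he proved that the weights are polynomials in $x$ and $-y$, conjectured that their coefficients are nonnegative, and asked for objects generalizing multiline queues which would account for them. Kim and Williams [10] expressed the weights as products of double Schubert polynomials for a pattern-avoiding class of states, exponentially many among the $n!$. For three types, general rates can be handled by tableaux [15]. Multiline queues have also been extended in other directions, including partial asymmetry [17] and open boundaries [16].

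Our main result, Theorem 2.1, covers every state, all $m_1,\dots,m_n$, and all positive rates $x_\alpha-y_\beta$. It writes the weight of $u$ as a sum of exactly $\kappa(u)$ terms, each a product of $(n-1)N$ reciprocal rates.

The proof has two steps. We first attach a variety to each state, and find a minor whose weight is the total jump rate out of that state. We then show that this minor vanishes on the varieties of the states from which one can jump in. This gives the inequality "flow out $\ge$ flow in" at every state. The two flows have the same total, so each inequality is an equality.

The idea of realizing a stationary vector by multidegrees comes from the work of Di Francesco and Zinn-Justin [7] and of Knutson and Zinn-Justin [12] on the Brauer loop model. We also rely on the Gröbner methods of Knutson and Miller [11].

The theorem has two limitations. Its terms are read off from an initial ideal, and we do not have a local queueing rule matching them with individual multiline queues. That there are $\kappa(u)$ of them is deduced from [8]. Also, we treat only the cycle, and not $\mathbb Z$.

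Section 2 gives the construction and the main result, and Sections 3 and 4 contain its proof. In Section 5 we show that the sorted state is the most probable one when $x_\beta\ge y_\beta$ for $1<\beta<n$. In Section 6 we prove the conjectures of Cantini and of Lam and Williams.

## 2. Main result

### 2.1. The construction

A *periodic matrix* is a complex $\mathbb Z\times\mathbb Z$ matrix $M$ such that $M(i+N,j+N)=M(i,j)$, and $M(i,j)=0$ when $j-i$ is sufficiently negative. These matrices form a ring.

A *cell* is a pair $(i,j)$ taken modulo $(N,N)$. It is *forward* if $j\ge i$ and *backward* otherwise. Given a state $u$, the *weight* of the cell $(i,j)$ is $r_{u(i),u(j)}$. An *inversion* is a backward cell with $u(i)<u(j)$. Its weight is thus the rate at which the particle at $i$ would overtake the particle at $j$.

Write $i^+$ and $i^-$ for the nearest sites to the right and left of $i$ with the same type as $i$. Call $M$ *$u$-triangular* if $M(i,j)=0$ whenever $u(i)>u(j)$. Let $\mathcal A_u$ be the set of $u$-triangular periodic matrices $A$ such that

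- $A(i,j)=0$ for $j\le i$;
- $A(i,i^+)$ is nonzero and depends only on $u(i)$.

Lemma 3.1 shows that each $A\in\mathcal A_u$ is invertible, and that $A^{-1}$ vanishes at all inversions outside the finite set

$$I_u=\{\text{inversions }(i,j):\ i-j<(u(j)-u(i)+1)N\}.$$

Define the irreducible variety $Y_u\subset\mathbb C^{I_u}$ as the closure of

$$\big\{(A^{-1}(i,j))_{(i,j)\in I_u}:\ A\in\mathcal A_u,\ A(i,i^+)=1\text{ for all }i\big\}.$$

Given an irreducible variety $Y\subset\mathbb C^I$ and a monomial order, consider the scheme defined by the initial ideal of $Y$. Its components of dimension $\dim Y$ are coordinate subspaces $\mathbb C^F$ with $F\subset I$. We call these sets $F$, repeated according to multiplicity, the *facets* of $Y$. If the order refines total degree, there are $\deg Y$ facets.

Fix any such order, let $\mathcal F_u$ be the multiset of facets of $Y_u$, and put

$$\Psi_u=\sum_{F\in\mathcal F_u}\ \prod_{(i,j)\in F}\frac1{r_{u(i),u(j)}}. \tag{2.1}$$

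The multiset $\mathcal F_u$ does not depend on the rates.

**THEOREM 2.1.** *Let $m_1,\dots,m_n$ be arbitrary.*

(i) *The multiset $\mathcal F_u$ has $\kappa(u)$ members, each a set of $(n-1)N$ inversions of $u$.*

(ii) *Whenever $x_\alpha>y_\beta$ for all $\alpha<\beta$, the stationary distribution is $\pi(u)=\Psi_u/\sum_{u'}\Psi_{u'}$.*

So the multiline queues can be given weights, each a product of $(n-1)N$ reciprocal rates, under which the bottom line is stationary. For equal rates all the weights agree, and this is the statement of [8, Theorem 2.2].

For example, take $N=n=3$ and $u=(1,2,3)$. Then $I_u$ has two cells of weight $r_{12}$, two of weight $r_{23}$ and three of weight $r_{13}$. The variety $Y_u\subset\mathbb C^7$ is the quadric

$$M(1,-6)=M(1,-4)\,M(2,-3).$$

Its two facets omit $(1,-4)$ and $(2,-3)$ respectively. For $(3,2,1)$ there is a single facet. We find

$$\Psi_{123}=\frac{r_{12}+r_{23}}{r_{12}^2r_{23}^2r_{13}^3},\qquad \Psi_{321}=\frac{1}{r_{12}^2r_{23}^2r_{13}^2}.$$

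### 2.2. Multidegrees

Our vector spaces have coordinates with weights of the form $r_{\alpha\beta}$. The torus $(\mathbb C^*)^n\times(\mathbb C^*)^n$ acts by multiplying such a coordinate by $\xi_\alpha/\eta_\beta$. An invariant subvariety $Z$ has a *multidegree* $[Z]$, which is its equivariant cohomology class and is a polynomial in $x,y$. Let $\varepsilon(Z)$ be $[Z]$ divided by the product of the weights of all the coordinates. It is unchanged by equivariant linear embeddings, and multiplicative over products.

We use the following standard facts; see [11] and [18, Chapter 8].

- **(M1)** For irreducible $Z$ and any monomial order, $\varepsilon(Z)$ is the sum over the facets of $Z$ of the product of the reciprocal weights of their elements. In particular $\varepsilon(Z)>0$ when the weights are positive, and $\varepsilon(Z)=\deg Z$ at $x=1$, $y=0$.
- **(M2)** If a polynomial $f$ is homogeneous of weight $w$ and is not identically zero on the irreducible variety $Z$, then $w[Z]$ is the sum of the multidegrees of the components of $Z\cap\{f=0\}$, counted with positive multiplicities.
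- **(M3)** Multidegree is constant in flat families of invariant subschemes, and is additive over top-dimensional components counted with multiplicity.

Inequalities between multidegrees are always understood at real values of $x,y$ making all the relevant weights positive.

**LEMMA 2.2.** *Let $Z\subset E$ and $Z'\subset E'$ be irreducible invariant varieties of equal dimension. Let $L_\tau:E\to E'$ be equivariant linear maps whose entries are Laurent polynomials in $\tau$. Suppose that, for some fixed $k$, every point in a dense subset of $Z'$ has the form $\lim_{\tau\to0}L_\tau z_\tau$ with $z_\tau\in Z$ and $z_\tau=O(|\tau|^{-k})$. Then $\varepsilon(Z')\le\varepsilon(Z)$, with equality if $\deg Z'=\deg Z$.*

PROOF. For $\tau\ne0$, the variety $\{(L_\tau z,\tau^{k+1}z):z\in Z\}$ is a linearly embedded copy of $Z$. Its flat limit at $\tau=0$ contains $Z'\times\{0\}$, which is a component because of its dimension. By (M3), $\varepsilon(Z)-\varepsilon(Z')$ is a sum of terms $\varepsilon(Z'')$. If the degrees agree, this sum is empty by (M1). □

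## 3. Inverses of periodic matrices

Let $S$ be the permutation matrix with $S(i,i^+)=1$. Let $\mathcal B_u$ be the space of $u$-triangular periodic matrices $B$ with $B(i,k)=0$ unless $i<k^+$. Let $\mathcal B_u^*$ consist of those whose diagonal entries are nonzero and depend only on the type. Then $\mathcal A_u=\mathcal B_u^*S$.

**LEMMA 3.1.** *Let $A\in\mathcal A_u$.*

(i) *The inverse $M=A^{-1}$ exists and is $u$-triangular. Each of its entries is a Laurent polynomial in finitely many entries of $A$. Among backward cells, $M$ is supported on $I_u$ and the cells $(i,i^-)$, and $M(i,i^-)=1/A(i^-,i)$.*

(ii) *If $\Delta$ is $u$-triangular and supported on forward cells, then $(M+\Delta)^{-1}\in\mathcal A_u$.*

PROOF. Write $A=(D-X)S$, where $D$ is diagonal and $X\in\mathcal B_u$ has zero diagonal. Then

$$M=S^{-1}\sum_{k\ge0}(D^{-1}X)^kD^{-1}.$$

Expand an entry as a sum over paths. The first step goes from $i$ to $i^-$, at most $N$ sites to the left. Each later step either keeps the type and moves right, or raises the type and ends fewer than $N$ sites to the left of its start. So only finitely many paths join two given sites, and all of (i) follows.

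For (ii), use $(M+\Delta)^{-1}=A-A\Delta A+A\Delta A\Delta A-\cdots$. Every term after the first is a product of two $u$-triangular matrices supported on $j>i$. Such a product vanishes at $(i,i^+)$, since no site strictly between $i$ and $i^+$ has type $u(i)$. □

Let $\mu_\alpha$ be the common value of $M(i,i^-)$ over sites of type $\alpha$; it has weight $r_{\alpha\alpha}$. Let $V_u\subset\mathbb C^n\times\mathbb C^{I_u}$ be the closure of the set of points $(\mu,M|_{I_u})$ as $A$ ranges over $\mathcal A_u$. This variety is irreducible and invariant. It is the closure of the orbit of $\{(1,\dots,1)\}\times Y_u$ under the $\xi$-torus, so $\dim V_u=n+\dim Y_u$.

Let $u_0$ be the state whose values at $1,\dots,N$ are weakly decreasing.

**LEMMA 3.2.** *The variety $Y_{u_0}$ is a coordinate subspace with $m_\alpha+m_\beta$ coordinates of weight $r_{\alpha\beta}$ for each $\alpha<\beta$, and $V_{u_0}=\mathbb C^n\times Y_{u_0}$. In particular $\dim Y_{u_0}=(n-1)N$.*

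PROOF. We first check that $\mathcal B_{u_0}$ is closed under products. Suppose that $i<k^+$ and $k<j^+$, with $u_0(i)\le u_0(k)\le u_0(j)$. We need $i<j^+$.

If $i$ and $k$ have the same type then $i\le k$, and if $k$ and $j$ have the same type then $k\le j$. Both cases are immediate. Otherwise write $q(i)=\lceil i/N\rceil$. Types decrease within each period, so $q(i)<q(k^+)\le q(k)+1$ and $q(k)<q(j^+)$. Hence $i<j^+$.

By the series in Lemma 3.1, $\mathcal B_{u_0}^*$ is therefore a group, and the inverses of the elements of $\mathcal A_{u_0}$ form the set $S^{-1}\mathcal B_{u_0}^*$. Their entries at inversions with $i^-<j^+$ are arbitrary, and those at other inversions vanish.

Fix types $\alpha<\beta$. If $i$ is the first site of a run of $\alpha$'s, there are $m_\beta+1$ such inversions $(i,j)$ with $j$ of type $\beta$. For each of the other $m_\alpha-1$ sites of the run there is one. □

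Next we construct the minors. For a periodic matrix $M$, define an $N\times N$ matrix of Laurent series, indexed by $\mathbb Z_N$, by

$$M[s]_{ij}=\sum_{j'\equiv j}M(i,j')\,s^{j'-i}.$$

The map $M\mapsto M[s]$ is multiplicative. For $C\subset\mathbb Z_N$, let $f_C(M)$ be the coefficient of $s^{|C|-nN}$ in the minor of $M[s]$ with rows $\{c+1:c\notin C\}$ and columns $\{c:c\notin C\}$.

On matrices with a given lower bound for $j-i$ on their support, $f_C$ is a polynomial in finitely many entries. It is homogeneous of degree $N-|C|$ and of weight

$$\sum_{c\notin C}r_{u(c+1),u(c)}. \tag{3.1}$$

**LEMMA 3.3.** *Let $A$ be a periodic matrix supported on $j>i$, with $\det A[s]=\delta s^{nN}+O(s^{nN+1})$ and $\delta\ne0$. Then*

$$f_C(A^{-1})=\pm\,\delta^{-1}\prod_{c\in C}A(c,c+1).$$

*Every $A\in\mathcal A_u$ satisfies these hypotheses.*

PROOF. By Jacobi's identity for complementary minors, the minor defining $f_C$ equals $\pm1/\det A[s]$ times the minor of $A[s]$ with rows $C$ and columns $C+1$. All entries of $A[s]$ are divisible by $s$, and the only terms of order one are $A(c,c+1)s$. So the latter minor is $\pm s^{|C|}\prod_{c\in C}A(c,c+1)$ plus higher terms.

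For $A\in\mathcal A_u$, the matrix $A[s]$ is block triangular when sites are grouped by type. In row $i$ of a diagonal block, the unique term of lowest order is $A(i,i^+)s^{i^+-i}$. Each of the $n$ blocks therefore has a determinant of order exactly $N$. □

## 4. The balance equations

For an ascent $c$ of $u$, let $u^c$ be the state obtained by exchanging the particles at $c$ and $c+1$. The jumps into $u$ are exactly those from the states $u^c$, and they have rates $r_{u(c),u(c+1)}$. Let $\rho(u)$ be the total rate out of $u$, and let $\operatorname{des}(u)$ be the number of descents.

**PROPOSITION 4.1.** *Every $Y_u$ has dimension $(n-1)N$. With sums over the ascents of $u$,*

$$\rho(u)\,\varepsilon(V_u)=\sum_c r_{u(c),u(c+1)}\,\varepsilon(V_{u^c}), \tag{4.1}$$

$$\operatorname{des}(u)\deg Y_u=\sum_c\deg Y_{u^c}. \tag{4.2}$$

PROOF. Fix $u$. Let $J$ be the set of forward cells with $u(i)\le u(j)$ and $j-i\le\ell$, where $\ell$ is large enough that all the $f_C$ are functions of $(\mu,M|_{I_u},M|_J)$. Let $\widehat V$ be the closure of the set of these triples for $M=A^{-1}$, $A\in\mathcal A_u$. By Lemma 3.1(ii),

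$$\widehat V=V_u\times\mathbb C^J.$$

For an ascent $c$, define $\widehat V_c\subset\widehat V$ in the same way, using only those $A$ with $A(c,c+1)=0$.

Conjugate by the periodic transposition of $c$ and $c+1$. This changes the relative order of no other pair of sites. It therefore identifies $\{A\in\mathcal A_u:A(c,c+1)=0\}$ with $\mathcal A_{u^c}$. The cell $(c,c+1)$ becomes an inversion of $u^c$, and the other cells of $J$ remain forward. Applying Lemma 3.1(ii) to $u^c$, and ignoring coordinates which vanish identically, we get

$$\widehat V_c\cong V_{u^c}\times\mathbb C^{J\setminus\{(c,c+1)\}}. \tag{4.3}$$

Now take $C=\{c:u(c)\le u(c+1)\}$ and $f=f_C$. The complement of $C$ is the set of descents. So $f$ has degree $\operatorname{des}(u)$ and, by (3.1), weight $\rho(u)$.

By Lemma 3.3, $f$ is not identically zero on $\widehat V$, but vanishes on every $\widehat V_c$. The $\widehat V_c$ are distinct, since $f_{\{c\}}$ vanishes on $\widehat V_c$ and not on $\widehat V_{c'}$ for $c'\ne c$.

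Since $\widehat V_c$ is a proper subvariety of $\widehat V$, (4.3) gives $\dim V_{u^c}\le\dim V_u$. The chain is irreducible, so all the $V_u$ have the same dimension, which is given by Lemma 3.2. Thus the $\widehat V_c$ are distinct components of $\widehat V\cap\{f=0\}$.

Suppose that $x_\alpha>y_\beta$ for all $\alpha,\beta$. By (M1) and (M2),

$$\rho(u)\,\varepsilon(\widehat V)\ge\sum_c\varepsilon(\widehat V_c).$$

Multiplying by the weights of the cells of $J$ and using (4.3), we obtain (4.1) with $\ge$ in place of $=$.

Sum this inequality over $u$. Both sides become $\sum_u\rho(u)\varepsilon(V_u)$, so equality holds for each $u$. As the parameters range over an open set, (4.1) is an identity of rational functions.

For (4.2), repeat the construction with $\mu=(1,\dots,1)$. The zero set of $f$ in $Y_u\times\mathbb C^J$ has distinct components linearly isomorphic to $Y_{u^c}\times\mathbb C^{|J|-1}$. Bézout's inequality gives (4.2) with $\ge$, and summing over $u$ again forces equality. □

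PROOF OF THEOREM 2.1. Three functions of $u$ satisfy the balance equations for equal rates: $\deg Y_u$ by (4.2), $\deg V_u$ by (4.1), and $\kappa(u)$ by [8, Theorem 2.2]. They are therefore proportional. All three equal 1 at $u_0$, by Lemma 3.2 and [8, Theorem 5.1(ii)]. Hence

$$\deg Y_u=\deg V_u=\kappa(u). \tag{4.4}$$

Together with the dimension of $Y_u$, this proves (i).

For (ii), order the monomials on $\mathbb C^n\times\mathbb C^{I_u}$ by first comparing their $I_u$-parts in the chosen order, and then their $\mu$-parts. Setting $\mu=1$ sends the ideal of $V_u$ into that of $Y_u$. Conversely, each element of the ideal of $Y_u$ can be homogenized for the $\xi$-torus using the variables $\mu_\alpha$, and the result vanishes on $V_u$.

In a polynomial homogeneous for this torus, the $I_u$-part of a monomial determines its $\mu$-part. So setting $\mu=1$ in the initial ideal of $V_u$ gives the initial ideal of $Y_u$.

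The facets of $V_u$ containing all of $\mu_1,\dots,\mu_n$ therefore correspond, with multiplicities, to $\mathcal F_u$. By (4.4) there are no other facets. Now (M1) gives

$$\varepsilon(V_u)=\Psi_u\prod_{\alpha=1}^n r_{\alpha\alpha}^{-1}. \tag{4.5}$$

The product does not depend on $u$, so $\Psi$ satisfies the identity (4.1). Finally, (2.1) involves only the $r_{\alpha\beta}$ with $\alpha<\beta$, and is positive whenever these are. □

## 5. States of maximal weight

For equal rates, the least probable states were found in [8, Theorem 5.1]. Lam [13, Conjecture 1] conjectured that, for equal rates and $N=n$, the most probable state is the sorted one. Let $u_1=1^{m_1}2^{m_2}\cdots n^{m_n}$ be the sorted state. Aas [1] proved that

$$\kappa(u_1)=\prod_{\beta=1}^n\binom{N-m_\beta}{m_1+\dots+m_{\beta-1}}. \tag{5.1}$$

Weighted product formulas are known for $y=0$ [1, 2] and for $N=n$ [6]. We know of no earlier proof of maximality.

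For each $\beta$, form a rectangular array as follows. Its first row has label $\beta$, followed by $m_\alpha$ rows of label $\alpha$ for each $\alpha<\beta$. Its first column has label $\beta$, followed by $m_\gamma$ columns of label $\gamma$ for each $\gamma>\beta$. A cell with labels $(\alpha,\gamma)$ has weight $r_{\alpha\gamma}$.

Consider paths from the top left cell to the bottom right cell, with steps down or right. Let $H_\beta$ be the sum over these paths of the product of the reciprocal weights of all cells on the path except the first.

**THEOREM 5.1.** *We have $\Psi_{u_1}=H_1\cdots H_n$. If the rates are positive and $x_\beta\ge y_\beta$ for $1<\beta<n$, then $\pi(u)\le\pi(u_1)$ for every state $u$.*

The extra condition includes equal rates and the case $y=0$. It cannot be omitted: in the example of Section 2.1, $\Psi_{123}-\Psi_{321}$ has the sign of $x_2-y_2$.

PROOF. Let $Q_\beta$ be the variety of matrices of rank at most one in the $\beta$th array. Its facets for an antidiagonal order are the paths above, so $\varepsilon(Q_\beta)=H_\beta/r_{\beta\beta}$. The product $Q=\prod_\beta Q_\beta$ has dimension $(n-1)N+n=\dim V_u$, and its degree is the right side of (5.1). We apply Lemma 2.2 to $Q$ and $V_u$.

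By Lemma 3.1(ii), we may delete the forward entries of $A^{-1}$ between sites of equal type. Entries of $A$ far from the diagonal do not affect the backward entries of $A^{-1}$. So a dense subset of $V_u$ comes from matrices $A=DS+X$, where $D$ is diagonal and constant on types, and $X$ is supported on finitely many cells, all with $i<j$ and $u(i)<u(j)$.

Put $\theta_\beta=\beta\tau$ and $t_\beta=\theta_\beta^{m_\beta}$. The $t_\beta$ are distinct for small $\tau\ne0$. Let $\Theta$ be diagonal with $\Theta(i,i)=\theta_{u(i)}$, and set $A_\tau=A-D\Theta$. Encode $A_\tau$ by the polynomial matrix

$$A_\tau(t)_{ij}=\sum_kA_\tau(i,j+kN)\,t^k,\qquad 1\le i,j\le N.$$

This is block triangular by type. The determinant of its $\beta$th block is a nonzero constant, independent of $\tau$, times $t-t_\beta$. Hence

$$A_\tau(t)^{-1}=P(t)+\sum_\beta\frac{K_\beta}{t-t_\beta},$$

where $P$ is polynomial. Each $K_\beta$ has rank one, being the product of a right and a left null vector of $A_\tau(t_\beta)$. The adjugate formula gives $K_\beta=O(|\tau|^{-h})$, with $h$ independent of $A$.

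The right null vector vanishes on types above $\beta$, and on type $\beta$ it is proportional to $(1,\theta_\beta,\theta_\beta^2,\dots)$. The left null vector vanishes on types below $\beta$, and on type $\beta$ it is proportional to $(1,\theta_\beta^{-1},\theta_\beta^{-2},\dots)$. Thus $K_\beta$ is recovered from one of its submatrices $z_\beta\in Q_\beta$ by an equivariant linear map. This map is Laurent polynomial in $\tau$ and does not depend on $A$.

Let $M_\tau(i,j+kN)$ be the coefficient of $t^k$ in the Laurent expansion of $(A_\tau(t)^{-1})_{ij}$ on $|t|=1$. At every backward cell,

$$M_\tau(i,j+kN)=\sum_\beta K_\beta(i,j)\,t_\beta^{-k-1}. \tag{5.2}$$

For $k<0$ this is the geometric series. For $k=0$ and $j<i$, it holds because $A_\tau(0)^{-1}=P(0)-\sum_\beta K_\beta/t_\beta$ is upper triangular.

Evaluate (5.2) at the cells of $I_u$, and at one cell $(i,i^-)$ of each type. This defines an equivariant linear map $L_\tau$ of $(z_1,\dots,z_n)$. As $\tau\to0$, $A_\tau(t)^{-1}$ converges uniformly on $|t|=1$ to $A(t)^{-1}$. So $L_\tau(z_1,\dots,z_n)$ tends to the point of $V_u$ given by $A$.

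Lemma 2.2 and (4.5) now give $\Psi_u\le H_1\cdots H_n$ whenever $r_{\alpha\gamma}>0$ for all $\alpha\le\gamma$. Neither side involves $y_1$ or $x_n$. By continuity, the inequality holds under the stated condition.

For $u=u_1$ the degrees of $Q$ and $V_u$ agree, by (4.4) and (5.1). So equality holds on an open set of parameters, and hence identically. □

## 6. Positivity properties

From now on $N=n$, so there is one particle of each type. Put

$$\psi_u=\Psi_u\prod_{\alpha<\beta}r_{\alpha\beta}^{\,\beta-\alpha+1}.$$

By Lemma 3.2, $\psi_{u_0}=\prod_{\alpha<\beta}r_{\alpha\beta}^{\,\beta-\alpha-1}$. Up to reflection of the cycle, this is the normalization of [6, 10]. At $y=0$, $\psi_u$ is the weight $\zeta(u^{-1})$ of [14].

**THEOREM 6.1.** *Each $\psi_u$ is a sum of $\kappa(u)$ monomials in the rates $r_{\alpha\beta}$, $\alpha<\beta$. In particular it has nonnegative integer coefficients as a polynomial in $x$ and $-y$, as conjectured in [6].*

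PROOF. The set $I_u$ has exactly $\beta-\alpha+1$ cells of weight $r_{\alpha\beta}$. So (2.1) becomes $\psi_u=\sum_{F\in\mathcal F_u}\prod_{(i,j)\in I_u\setminus F}r_{u(i),u(j)}$. □

Put $y'_j=y_{n+1-j}$ for $j\le n$, and let $y'_j$ be further indeterminates for $j>n$. Write $\mathfrak S_v(x;y')$, $v\in S_\infty$, for the double Schubert polynomials.

**THEOREM 6.2.** *For every state $u$,*

$$\psi_u=\sum_vc_{u,v}\,\mathfrak S_v(x;y'),$$

*where each $c_{u,v}$ is a polynomial with nonnegative integer coefficients in the differences $y'_{j+1}-y'_j$. In particular, at $y=0$, $\psi_u$ is a nonnegative integer combination of Schubert polynomials.*

The last sentence is Conjecture 1(3) of [14]. To prove the theorem, we replace $V_u$ by a variety with the same multidegree, up to an explicit factor, and a larger symmetry group.

### 6.1. Removing the triangularity

A *lift* of $u$ is a sequence of integers $p_1>\dots>p_n$ with $u(p_\alpha)=\alpha$. Lifts correspond to the alcoves of the dominant chamber used in [13]. For $\alpha<\beta$, put

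$$a_{\alpha\beta}=\lfloor(p_\alpha-p_\beta)/n\rfloor,\qquad |a|=\sum_{\alpha<\beta}a_{\alpha\beta}.$$

Let $\mathcal O=\mathbb C[[t]]$ and

$$G_p=\{B\in GL_n(\mathcal O):\ t^{a_{\alpha\beta}}\text{ divides }B_{\alpha\beta}\text{ for all }\alpha<\beta\}.$$

The numbers $a_{\alpha\beta}$ weakly increase with $\beta$ and weakly decrease with $\alpha$. So $G_p$ is stable under left and right multiplication by invertible lower triangular matrices over $\mathcal O$.

For large $d$, let $W_p\subset\operatorname{Mat}_n(\mathcal O/t^d)$ be the closure of $\{B^{-1}:B\in G_p\}$. Every coefficient of the $(\alpha,\beta)$ entry is given weight $r_{\alpha\beta}$. Inversion is an automorphism of the variety $GL_n(\mathcal O/t^d)$. Hence $W_p$ is irreducible of codimension $|a|$, and $[W_p]$ is independent of $d$.

**PROPOSITION 6.3.** *For every lift $p$ of $u$, $[W_p]$ equals $\chi_p:=\Psi_u\prod_{\alpha<\beta}r_{\alpha\beta}^{\,a_{\alpha\beta}+2}$.*

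PROOF. Identify periodic matrices with $n\times n$ matrices of Laurent series by

$$M_{\alpha\beta}=\sum_kM(p_\alpha,p_\beta+kn)\,t^k.$$

Then $\mathcal A_u$ is the set of matrices $tB$ with $B\in G_p$ upper triangular. We take $x_\alpha>y_\beta$ for all $\alpha,\beta$.

*Step 1: $[W_p]\ge\chi_p$.* Let $T_p$ be the closure of the set of inverses of upper triangular elements of $G_p$, modulo $t^d$. It has codimension $|a|$ among upper triangular matrices.

For $A=tB$, the coefficient of $t^k$ in $(B^{-1})_{\alpha\beta}$ is $A^{-1}(p_\alpha,p_\beta+(k-1)n)$. Among $k\ge0$, this cell is backward for $a_{\alpha\beta}+2$ values of $k$ if $\alpha<\beta$, and for one value if $\alpha=\beta$. By Lemma 3.1(ii), $T_p$ is the product of $V_u$ with the space of forward coordinates.

Let $Z'$ be the product of $T_p$ with the space of strictly lower triangular matrices. Then $\dim Z'=\dim W_p$, and $[Z']=\chi_p$ by (4.5).

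Take $M=B^{-1}$ with $B\in G_p$ upper triangular, and let $K$ be strictly lower triangular. Then $M(1+\tau K)\in W_p$. Let $L_\tau$ multiply the entries below the diagonal by $\tau^{-1}$. As $\tau\to0$, $L_\tau(M(1+\tau K))$ tends to $M$ plus the strictly lower part of $MK$. This lower part is arbitrary, because the lower right square blocks of $M$ are invertible. So Lemma 2.2 applies.

*Step 2: an inequality in the other direction.* Let $c$ be an ascent, with $u(c)=\alpha<\beta=u(c+1)$. Adding 1 to $p_\alpha$ and subtracting 1 from $p_\beta$ gives a lift $p^c$ of $u^c$. This increases $a_{\alpha\beta}$ by one and leaves the other entries of $a$ unchanged. Theorem 2.1 therefore gives

$$\rho(u)\chi_p=\sum_c\chi_{p^c}. \tag{6.1}$$

For any $B\in G_p$, the periodic matrix $A=tB$ is supported on $j>i$. For the entries of $B$ below the diagonal, this holds because $p$ is decreasing. Also $\det A[s]=s^{n^2}\det B(s^n)$, so Lemma 3.3 applies to $A$.

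The subset $G_{p^c}$ of $G_p$ is defined by $A(c,c+1)=0$. Thus the polynomial $f$ of Section 4 is not identically zero on $W_p$, and vanishes on the distinct divisors $W_{p^c}$. By (M2),

$$\rho(u)[W_p]\ge\sum_c[W_{p^c}]. \tag{6.2}$$

Suppose that $[W_p]=\chi_p$. Then (6.1), (6.2) and Step 1 force $[W_{p^c}]=\chi_{p^c}$ for every ascent $c$.

*Step 3: induction on $|a|$.* If $|a|=0$, the $p_\alpha$ are consecutive, $u$ is a rotation of $u_0$, and $[W_p]=1=\chi_p$.

If some descent has types $\beta>\alpha$ with $a_{\alpha\beta}\ge1$, we can undo the move of Step 2 there. This writes $p$ as $\tilde p^{\,c}$ for a lift $\tilde p$ with smaller $|a|$, and induction applies.

Otherwise every descent with types $\beta>\alpha$ has $p_\beta=p_\alpha-1$. Suppose that $p_1,\dots,p_\alpha$ are consecutive and $\alpha<n$. The site $p_\alpha-1$ then has a type $\beta>\alpha$, so it is a descent. Hence $p_\beta=p_\alpha-1$, which forces $\beta=\alpha+1$. It follows that all the $p_\alpha$ are consecutive, and $|a|=0$. □

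### 6.2. The Schubert expansion

The next lemma adapts a familiar argument for cycles invariant under a Borel subgroup. The form of positivity is that of Graham [9].

**LEMMA 6.4.** *Let $Z\subset\operatorname{Mat}_n(\mathcal O/t^d)^k$ be closed and irreducible, and give the coordinates in position $(\alpha,\beta)$ the weight $x_\alpha-y'_\beta$. Suppose that $Z$ is stable under all maps*

$$(M_1,\dots,M_k)\mapsto(LM_1U_1,\dots,LM_kU_k),$$

*where $L\in GL_n(\mathbb C)$ is lower triangular and the $U_i\in GL_n(\mathcal O/t^d)$ are upper triangular. Then $[Z]$ has an expansion of the form in Theorem 6.2.*

PROOF. The coefficient of $\mathfrak S_v(x;y')$ in $[Z]$ is $(\partial_v[Z])|_{x=y'}$, where $\partial_v$ is the divided difference operator in $x$. Adding unconstrained rows at the bottom and columns on the right preserves both $[Z]$ and the hypothesis. So we may assume that $v\in S_n$.

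Let $B_-$ be the lower triangular subgroup of $GL_n(\mathbb C)$, and let $P_i$ be generated by $B_-$ and the transposition $(i,i+1)$. Localization at the two fixed points of $P_i/B_-$ shows that the proper map $P_i\times^{B_-}Z\to P_iZ$ pushes the fundamental class forward to $\partial_i[Z]$; see also [12]. Hence $\partial_i[Z]$ is a nonnegative integer multiple of $[P_iZ]$.

The variety $P_iZ$ again satisfies the hypothesis. By iteration, it is enough to show that $[Z]|_{x=y'}$ has nonnegative integer coefficients in the $y'_{j+1}-y'_j$.

Setting $x=y'$ restricts the action to conjugation by diagonal matrices, which fixes the point $(1,\dots,1)$. We may compute the class by restricting it to this point.

The tuples whose leading principal minors are all units form an invariant open neighborhood of the point. By LU factorization, this neighborhood is equivariantly isomorphic to $\mathcal L\times\mathcal U$. Here $\mathcal L$ is the affine space of tuples of lower unitriangular matrices, and $\mathcal U$ is the group of tuples $(U_1,\dots,U_k)$.

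Since $Z$ is stable under $\mathcal U$, it meets the neighborhood in $Z_0\times\mathcal U$ for an invariant subvariety $Z_0\subset\mathcal L$, possibly empty. So $[Z]|_{x=y'}$ is the multidegree of $Z_0$ in $\mathcal L$. The weights of $\mathcal L$ are $y'_\alpha-y'_\beta$ with $\alpha>\beta$, and Gröbner degeneration, as in (M1), expresses this multidegree as a sum of products of them. □

PROOF OF THEOREM 6.2. Choose a lift with $0<p_\alpha-p_{\alpha+1}<n$ for all $\alpha<n$. For $\alpha<\beta$, put $e_{\alpha\beta}=\beta-\alpha-1-a_{\alpha\beta}$.

We have $e_{\alpha,\alpha+1}=0$. Increasing $\beta$ by one, or decreasing $\alpha$ by one, increases $a_{\alpha\beta}$ by at most one. So $e_{\alpha\beta}$ is nonnegative, weakly increasing in $\beta$ and weakly decreasing in $\alpha$.

Let $\Lambda\subset\operatorname{Mat}_n(\mathcal O/t^d)$ be the linear space on which $t^{e_{\alpha\beta}}$ divides the $(\alpha,\beta)$ entry for all $\alpha<\beta$. Both $\Lambda$ and $W_p$ are stable under left and right multiplication by invertible lower triangular matrices over $\mathcal O/t^d$. By Proposition 6.3,

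$$[W_p\times\Lambda]=[W_p]\prod_{\alpha<\beta}r_{\alpha\beta}^{\,e_{\alpha\beta}}=\psi_u. \tag{6.3}$$

Reverse the order of the columns and apply Lemma 6.4. □

Lemma 6.4 also applies to $W_p$ alone. So Schubert positivity persists after the factor $\prod r_{\alpha\beta}^{\,e_{\alpha\beta}}$ is removed from $\psi_u$.

For example, $u=(2,4,3,1)$ has the lift $p=(4,1,-1,-2)$. Here $a_{13}=a_{14}=1$, $e_{14}=e_{24}=1$, and all other entries of $a$ and $e$ vanish. The variety $W_p$ is defined by requiring the submatrix with rows $1,2$ and columns $2,3,4$ to have rank at most one at $t=0$. Then (6.3) gives $\psi_u=r_{14}r_{24}\,\mathfrak S_{1423}(x;y')$, in agreement with the entry for the reflected state $1342$ in [10, Table 1].
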